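\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H^1}
\newcommand{\GG}{\mathcal G}
\newcommand{\DD}{\mathcal D}
\newcommand{\mm}{\mathsf m}
\newcommand{\pf}[1]{\medskip\noindent{\bf Proof of #1.}}
\newcommand{\step}[1]{\smallskip\noindent{\it #1.}}

\title{\bf Cross-tie Walls with Many Scales:\\ The Sharp Wall Energy of a Soft Ferromagnetic Film}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the leading-order energy of a domain wall in a soft ferromagnetic film. We use the three-dimensional micromagnetic functional and allow arbitrary variation along the wall, with any number of Bloch lines. As the quality factor $Q$ tends to zero, a wall of angle $2\theta$ in a film of thickness $t$ has specific energy $(c_*+o(1))\,G(\cos\theta)\,t^2\ln^{-3/2}\frac1Q$. Here $G$ solves $(1-h^2)^2(-G'')^3=G$, and the universal constant $c_*$ is given by a cell problem for Burgers' equation. The bound is attained by a cross-tie wall with about $\ln\frac1Q$ generations of ties.
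\end{abstract}

\section*{1. Introduction}

In a soft ferromagnetic film, the core of a domain wall and its tails are separated by many decades. The logarithm $\Lambda$ of their ratio governs the wall energy. Which wall is cheapest depends on how much freedom the magnetization is given, and the following cases have been analyzed.
\begin{itemize}
\item Walls that do not vary in the tangential direction. Otto \cite{O} proved that the specific energy scales as $\min\{t^2/\Lambda,d^2\}$, where $t$ is the thickness and $d$ the exchange length. The two branches belong to the N\'eel wall and the asymmetric Bloch wall. D\"oring, Ignat and Otto \cite{DIO} derived the limiting energy at the cross-over.
\item Walls that may vary tangentially but have no Bloch lines. DeSimone, Kn\"upfer and Otto \cite{DKO} and Ignat and Otto \cite{IO} showed that the straight N\'eel wall, of energy $\frac\pi2(1-|\cos\theta|)^2t^2/\Lambda$, is asymptotically optimal among in-plane magnetizations. The results for $S^2$-valued fields in \cite{CIM,IO2} concern regimes in which Bloch lines are expensive.
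\item Cross-tie walls, which are observed in experiments and do contain Bloch lines. Alouges, Rivi\`ere and Serfaty \cite{ARS} proved that a periodic cross-tie pattern is optimal for a different energy, in which the cost of a weak wall is cubic in its angle. DeSimone, Kohn, M\"uller and Otto \cite{DKMO2} explained the period, partly by heuristic arguments. In a film the cost of a weak wall is quartic. Ambrosio, De Lellis and Mantegazza \cite{ADM} showed that microstructure lowers line energies with exponents above three.
\end{itemize}

In this paper we remove all restrictions on the wall and find its energy to leading order, for every angle. The construction exploits the effect found in \cite{ADM}. Weak ties, of angle about $\Lambda^{-1/2}$, are attached to the main wall on all scales between tail and core. Each generation changes the local angle of the main wall slightly, until almost nothing of that wall is left.

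Most of the work goes into the matching lower bound. We follow flow lines as in \cite{DKO,IO} and use entropies as in \cite{JK,DKMO1}. We also use Lipschitz truncation, the regularization of Lasry and Lions \cite{LL}, and a stopping-time decomposition in the manner of David and Semmes. With these tools we extract from any magnetization a competitor for the cell problem that drives the construction.

\section*{2. The specific wall energy}

We use the model of \cite{O} with two changes. The magnetization may depend on the tangential variable $x_2$, with any period $L$. Moreover, a field along the hard axis sets the wall angle $2\theta$. Let $h=\cos\theta\in(-1,1)$ and $\Omega=\R\times(\R/L\mathbb Z)\times(-\frac t2,\frac t2)$. A magnetization is admissible if
$$
m\in H^1_{loc}(\overline\Omega;S^2),\qquad m-(h,\pm\sqrt{1-h^2},0)\in L^2(\Omega\cap\{\pm x_1>0\}).
$$
Its energy is
$$
E(m)=d^2\int_\Omega|\nabla m|^2+Q\int_\Omega\big((m_1-h)^2+m_3^2\big)+\int|\nabla u|^2,
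$$
where $\int\nabla u\cdot\nabla\zeta=\int_\Omega m\cdot\nabla\zeta$ for all test functions $\zeta$ on $\R\times(\R/L\mathbb Z)\times\R$. We put
$$
e(h)=\inf_{L>0}\,\inf_m\frac{E(m)}L,\qquad\Lambda=\ln\frac1Q .
$$

Two objects enter the result. The first is the solution $G\in C[-1,1]\cap C^2(-1,1)$ of
\begin{equation}\label{ode}
(1-h^2)^2(-G'')^3=G>0\quad\mbox{in }(-1,1),\qquad G(\pm1)=0.
\end{equation}
The second is a cell problem for the potential form of Burgers' equation,
\begin{equation}\label{hj}
\phi_s+\tfrac12\phi_x^2=0 .
\end{equation}
A {\it pattern} is a continuous function on a half-plane $\{s>-s'\}$, $s'>0$, made of finitely many affine solutions of (\ref{hj}). No entropy condition is imposed. We require that no vertex lies on $\{s=0\}$, and that for $s\ge0$ the function vanishes outside a compact subset of $[0,1)\times(0,1)$. Let $r(x)$ be the largest $r$ such that the parallelogram
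$$
\{(s,x'):\ 0\le s\le r,\ |x'-x-s\phi_x(0,x)|\le r\}
$$
lies in $[0,1]^2$ and $\phi$ is affine on it. The variance, cost and depth of the pattern are
$$
\mathsf V=\frac12\int_0^1\phi_x(0,x)^2dx,\qquad
\mathsf C=\sum_{\rm edges}\int_{s>0}\Big(\frac{[\phi_x]^2}8\Big)^2ds,\qquad
\mathsf D=\int_0^1\ln\frac{10}{r(x)}\,dx .
$$
We set
\begin{equation}\label{gamma}
\gamma=\sup_{\rm patterns}\frac{\mathsf V-\mathsf C}{\mathsf D},\qquad c_*=\pi\sqrt{\frac3{2\gamma}} .
\end{equation}
The pattern $(a\min\{x-\frac14,\frac14+\frac a2-x\}-\frac{a^2}2s)_+$ has $\mathsf V=a^3/4$ and $\mathsf C=O(a^4)$. Hence $\gamma>0$.

\begin{proposition}\label{main}
The number $\gamma$ is finite. For all $t,d>0$ and all $h\in(-1,1)$,
$$
\lim_{Q\to0}\ \frac{\Lambda^{3/2}}{t^2}\,e(h)\;=\;c_*\,G(h).
$$
\end{proposition}

We shall see that $0.35\sin^2\theta\le G(\cos\theta)\le0.65\sin^2\theta$. So the limiting line tension is quadratic at small angles, and for every angle the N\'eel wall misses the minimum by a factor of order $\Lambda^{1/2}$. We do not evaluate $\gamma$ numerically, and we keep $t/d$ fixed.

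The following heuristics explain (\ref{ode}). Suppose that a unit length of wall costs $g(h,T)$ when $T$ logarithmic scales remain above the core. One generation of ties of angle $a$ costs about $a^3\sin\theta/T$. It changes $h$ by an amount with mean zero and variance about $a^2\sin^2\theta$. Optimizing in $a$ gives $\partial_Tg=-{\rm const}\,T^2\sin^4\theta\,(-\partial_h^2g)^3$. This equation is solved by a multiple of $T^{-3/2}G(h)$.

\section*{3. Proof}

We take $t$ as the unit of length. In the coordinates $p=(x,y)=(-x_2,x_1)$, the divergence of $(m_1,m_2)$ is, up to sign, its curl. We identify the plane with $\mathbb C$ and write
$$
v_h=e^{\pm i\theta}\quad\mbox{for }\pm y>0,\qquad h=\cos\theta,\quad 0<\theta<\pi .
$$
Up to a rigid motion and a sign, every straight jump of a curl-free unit field has this form. By $\lesssim$ we mean an inequality up to a constant, and subscripts indicate further parameters on which the constant depends.

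The first two lemmas give the upper bound.

\begin{lemma}\label{lG}
Problem (\ref{ode}) has exactly one solution. The function $k=G/(1-h^2)$ is even, $1/k$ is concave, and $2^{-3/2}\le k\le(\frac34)^{3/2}$. Moreover $G/\sqrt{1-h^2}$ decreases strictly on $[0,1)$.
\end{lemma}

\begin{lemma}\label{lup}
If $c>0$ and some pattern satisfies $c^2(\mathsf V-\mathsf C)>\frac32\pi^2\mathsf D$, then $\limsup\Lambda^{3/2}e(h)\le c\,G(h)$.
\end{lemma}

For the lower bound we localize the stray field. A {\it configuration} consists of $\R^2$-valued $H^1_{loc}$ fields $v$ on the plane and $W$ on the half-space $\{(p,z):z\ge0\}$, such that $|v|\le1$ and $v-W(\cdot,0)$ is a gradient. For a fixed $\eta_0>0$, its energy is the measure
$$
\mu=\tfrac12|\nabla W|^2\,dp\,dz+\eta_0\,(1-|v|^2+|\nabla v|^2)\,dp .
$$
Balls $B_r(p)$ and $b$-neighborhoods $Z_b$ of sets $Z$ are closed and taken in the half-space. Integrals of $v$ extend over their planar part.

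\begin{lemma}\label{lred}
For $\eps>0$ there is $\eta_0$ such that every admissible $m$ yields an $L$-periodic configuration with the following properties on one period: $\mu$ has mass at most $(1+\eps)E(m)$, $\int(v_1-h)^2\le E(m)/Q$, and $v-v_h\in L^2$.
\end{lemma}

An {\it entropy} is a smooth $\Phi:S^1\to\R^2$ with $\frac d{d\xi}\Phi(e^{i\xi})=\lambda(\xi)e^{i\xi}$, where $\lambda$ is real. We extend it smoothly to the plane so that near the circle
\begin{equation}\label{ext}
\Phi(\rho e^{i\xi})=\Phi(e^{i\xi})-i\lambda(\xi)(\rho-1)e^{i\xi}.
\end{equation}
On the circle, $D\Phi$ is then multiplication by $-i\lambda$. The entropy production is $\Pi(\zeta)=-\int\Phi(v)\cdot\nabla\zeta$. We use two theorems on curl-free unit fields $v$ in an open set.
\begin{itemize}
\item[(A)] (Jabin, Otto and Perthame \cite{JOP}.) Suppose $\Pi=0$ for all entropies. On every convex set at distance $\rho>0$ from the boundary, $v$ is a vortex $\pm\frac{p-p_0}{|p-p_0|}$ or has Lipschitz constant $\lesssim1/\rho$.
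\item[(B)] (De Lellis and Otto \cite{DO}.) Suppose $\Pi$ is a Radon measure for all entropies. There is a rectifiable set $J$ on which $v$ has strong one-sided traces, and $\Pi\llcorner J=[\Phi(v)]\cdot n\,\HH\llcorner J$. At $\HH$-a.e.\ point off $J$, the field $v$ has vanishing mean oscillation.
\end{itemize}

Let ${\rm fl}(B)$ be the least mean value of $|v-e|$ over $B$, among unit vectors $e$. We fix a small absolute constant $\eps_0$, then $C_0\gg1/\eps_0$, then $M\gg C_0^2$. A ball is {\it flat} if ${\rm fl}(B)\le\eps_0$. A ball $B_r(p)$ is {\it tame} if $B_\rho(p')$ is flat for all $\rho\in[r/M^2,r/M]$ and all $p'\in B_{r/2}(p)$ outside one exceptional disc of radius $C_0r/M$, with no exception allowed if $B_r(p)$ is itself flat. By (A), if a sequence of fields converges in $L^1$ on a ball to a curl-free unit field without entropy production, then the ball is eventually tame. Define
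$$
\kappa(\bar r)=\inf\Big\{(\ln r)^{3/2}\,\frac{\mu(B_r)}r:\ B_r\mbox{ is not tame},\ 2\le r\le\bar r\Big\},
$$
the infimum being over all configurations. By Poincar\'e's inequality, $\kappa(\bar r)>0$ for finite $\bar r$. That $\kappa(\infty)>0$ will only be known at the end, so we carry both cases along. If $\kappa(\infty)>0$, put $\bar r_n=\infty$ and $\kappa_n=\kappa=\min\{1,\kappa(\infty)\}$. Otherwise put $\bar r_n=n$, $\kappa_n=\kappa(n)$ and $\kappa=0$.

A {\it view} at scale $r\le\bar r_n$ is a configuration in which lengths and $\mu$ have been divided by $r$. For a view we write
$$
T=\ln r,\qquad\hat\mu=T^{3/2}\mu/\kappa_n,\qquad\delta=\kappa_0T^{-1/2}.
$$
Here $\kappa_0=1$ if $\kappa>0$. If $\kappa=0$, then $\kappa_0\in(0,1]$ is any fixed number and $n$ is so large that $\kappa_n\le\kappa_0$. Thus $T\mu\le\delta\hat\mu$, and a ball of radius $\rho\in[2/r,1]$ is tame if $\hat\mu(B_\rho)<\rho$.

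\begin{lemma}\label{lflat}
There is $c_0>0$ such that the following holds for large $T$. If $B_1$ is flat, $\mm=\hat\mu(B_1)$, and $\zeta$ is $1$-Lipschitz with support in $B_{c_0}$, then
\begin{equation}\label{key}
|\Pi(\zeta)|\lesssim\delta^2+(\delta\mm)^{2/3}+\mm^{3/2}.
\end{equation}
The same bound holds for the squared $L^2(B_{c_0})$-distance of $v$ from some unit field with Lipschitz constant $\lesssim1$.
\end{lemma}

Trivially $|\Pi(\zeta)|\lesssim{\rm fl}(B_1)$. Together with (\ref{key}), this gives for each $\eps>0$
\begin{equation}\label{key2}
|\Pi(\zeta)|\le\eps\,\mm+C_\eps\delta^2\qquad\mbox{if ${\rm fl}(B_1)$ is small enough,}
\end{equation}
with $C_\eps$ independent of $\kappa_0$.

A {\it limit pair} $(v,\hat\mu)$ on a relatively open subset of the half-space is a limit of views with $n,T\to\infty$. The fields converge in $L^1_{loc}$ and the measures weakly. Let $g(h)\in[0,\infty]$ be the infimum of all $g$ for which $(v_h,\,g\,\HH\llcorner\{y=z=0\})$ is a limit pair on the whole half-space.

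\begin{lemma}\label{llim}
\begin{itemize}
\item[(i)] Views with $n,T\to\infty$ and locally bounded $\hat\mu$ converge along a subsequence.
\item[(ii)] In a limit pair, $v$ is a curl-free unit field, and its entropy productions are Radon measures. We have $\Pi=[\Phi(v)]\cdot n\,\HH\llcorner J$ and $\hat\mu\ge g(h)\,\HH\llcorner J$, where $h$ is the tangential component of $v$ on $J$.
\item[(iii)] The function $g$ is even and lower semicontinuous, the infimum is attained when finite, and $g(h)\gtrsim1-h^2$.
\item[(iv)] If $\kappa>0$, then $(1+2\eps)\liminf\Lambda^{3/2}e(h)\ge\kappa\,g(h)$, with $\eps$ from Lemma \ref{lred}.
\end{itemize}
\end{lemma}

We shall touch $g$ from below by a multiple of $\GG=G^{1+\eps_1}$, where $\eps_1>0$ is small. The next two lemmas concern the touching point $h_0=\cos\theta_0\in[0,1)$.

\begin{lemma}\label{lcal}
There is an entropy with odd $\lambda$ such that $|[\Phi]\cdot n|\le\GG(h)$ for every straight jump, and $[\Phi]\cdot n=\GG(h)$ exactly for the jump $v_{h_0}$. Moreover $f:=-\lambda'(\theta_0)>0$ and
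\begin{equation}\label{fbound}
8f^3\sin\theta_0\le(1+2\eps_1)^3\,\GG(h_0).
\end{equation}
\end{lemma}

\begin{lemma}\label{lrig}
Let $v$ belong to a limit pair on the whole half-space, and suppose that $\HH$-a.e.\ jump of $v$ is $v_{h_0}$. If the mean of $|v-v_{h_0}|$ over $B_R(0)$ is sufficiently small for all large $R$, then $v$ is a translate of $v_{h_0}$.
\end{lemma}

The next lemma extracts patterns from rough solutions of (\ref{hj}). A continuous $\phi$ is a {\it subsolution} if
\begin{equation}\label{sub}
\phi(s',x')-\phi(s,x)\le\frac{(x'-x)^2}{2(s'-s)}\qquad\mbox{for }s<s'.
\end{equation}
Given a measure $\sigma$, a {\it characteristic} is an $H^1$ graph $x=\Gamma(s)$ along which
$$
w:=\tfrac12\dot\Gamma^2-\tfrac d{ds}\phi(s,\Gamma(s))\ \ge0
$$
is a function with $w^2ds\le\sigma\llcorner\Gamma$. Along an edge of a pattern, $w=[\phi_x]^2/8$. We fix a probability density in $C_0^\infty(2,3)$, and let $\varrho$ be its rescaling to a probability density on $(2s_0,3s_0)$.

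\begin{lemma}\label{lcell}
Let $\phi$ be a subsolution on $[s_0,1]\times[-5,5]$. Suppose that through every interior point there is a characteristic which extends to the boundary in both directions, and that
$$
|\phi|\le A,\qquad\int s^{1/4}d\sigma\le A,\qquad\sigma\{s\le5s_0\}\le A .
$$
Let $\eps>0$, $K\ge K(A,\eps)$, $s_0\le K^{-2}$ and $\Delta=\{s>s_0,\ Ks<\min\{x,1-x\}\}$. Then
\begin{equation}\label{cell}
\int\!\!\int_\eps^{1-\eps}\varrho'(s)\,\phi\,dx\,ds\le(1+\eps)\,\sigma(\Delta)+\gamma\ln\frac1{s_0}+C(A,\eps,K).
\end{equation}
Moreover $\|\phi_x\|_{L^5(\{s\le1/K,\,|x|\le2\})}\le C(A)$.
\end{lemma}

This yields a sharp bound for the entropy produced on $N$ consecutive scales on one side of a wall. With a large constant $L_0=L_0(\theta_0)$, put
$$
Y^*=\{|x|\le L_0,\ \tfrac18e^{-N}\le y\le L_0,\ z\le y\},\qquad\varpi=1+Ny^{1/4}+N\,1_{\{y\le100e^{-N}\}} .
$$
Let $\beta(x)=(1-|x|)_+$. Let $\xi$ be supported in $\{\frac12e^{-N}\le y\le3\}$, with $0\le\xi\le\beta$ and $|\nabla\xi|\le20/y$, and with $\xi=\beta$ for $3e^{-N}\le y\le\frac12$.

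\begin{lemma}\label{lblock}
Assume $\kappa>0$ and $\gamma<\infty$. Let $\Phi$ be as in Lemma \ref{lcal}, let $b,\eps>0$, and let $N$ be large. If $1/T$ and $\int_{Y^*}|v-e^{i\theta_0}|$ are small enough, depending on $N$, then
\begin{equation}\label{block}
\Pi(\xi)\le\frac{T^{3/2}}b\int_{\{3e^{-N}\le y\le\frac12,\ z\le e^{-N}\}}\beta\,d\mu
+\Big(\frac{4b^2}{\pi^2}\gamma f^3\sin\theta_0+\eps\Big)\frac NT+\eps\int_{Y^*}\varpi\,d\hat\mu .
\end{equation}
\end{lemma}

The last lemma results from summing (\ref{block}) over all scales.

\begin{lemma}\label{lsharp}
We have $\kappa>0$, $\gamma<\infty$ and $\kappa g\ge c_*G$.
\end{lemma}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lG}}
A solution is concave and has an integrable second derivative, so $\ln k\in C[-1,1]$. Put $F=-G''=(k/(1-h^2))^{1/3}$. The Hermite--Genocchi formula for divided differences turns (\ref{ode}) into
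$$
k(h)=\int_{\{\lambda_i\ge0,\ \lambda_0+\lambda_1+\lambda_2=1\}}F(\lambda_0h+\lambda_1-\lambda_2)\,d\lambda_1d\lambda_2 .
$$
As a map on $\ln k\in C[-1,1]$, the right side is a contraction with factor $\frac13$. It preserves the class of even $k$ with concave $1/k$. Indeed, $1/F$ is then concave, and harmonic means of positive concave functions are concave. This proves existence, uniqueness and concavity. It also shows that $k$ and $F$ increase on $[0,1)$.

From $k(0)\ge\frac12F(0)=\frac12k(0)^{1/3}$ and $k(1)=\frac12\int_0^1F\le\frac34k(1)^{1/3}$ we obtain the bounds on $k$, and also $F\ge2^{-1/2}>\max k$. Hence $G'+hk<0$ for $h>0$, which is the last claim.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lup}}
Let $I_i$ be the maximal dyadic intervals with $4|I_i|\le\inf_{I_i}r$. The function $r$ is $1$-Lipschitz and comparable to the distance from a finite set. Hence $\sum|I_i|\ln\frac1{|I_i|}\le\mathsf D$, and the intervals shorter than $\Lambda^{-4}$ have total length $O(\Lambda^{-4})$. Put
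$$
\mathsf k=c^2/\pi^2,\qquad\beta=\mathsf k\mathsf C/\mathsf D>0,\qquad\beta'=\beta/(1+2\beta).
$$

\step{Step 1: one generation}
A {\it site} is an interval of the axis $y=0$, of length $\ell=e^T$, along which the field is some $v_h$. It is {\it terminal} if $\sin\theta\le T^{-1/2}$ or $T\le\Lambda^{\beta'}$. For any other site put
$$
a=\frac c\pi\,T^{-1/2}\sin\theta\,|G''(h)|,\qquad H=\frac{\ell\sin\theta}a .
$$
By Lemma \ref{lG}, $a/\sin\theta\lesssim T^{-1/6}=o(1)$. We place the origin at the left end of the site and define a {\it block} by
$$
p=He^{i\theta}\big(s-\tfrac12a^2\phi-iax\big),\qquad v=e^{i\theta}\,\frac{1-ia\phi_x/2}{1+ia\phi_x/2}.
$$
The map $(s,x)\mapsto p$ is a piecewise affine homeomorphism. By (\ref{hj}), $v$ is the gradient of $H(s+\frac12a^2\phi)$. We use this field for $y>0$ and its mirror image for $y<0$. The result is again a curl-free unit field.

The axis corresponds to $s=ax\cot\theta+\frac12a^2\phi=o(1)$, and there $p=\ell x$. So it meets the same pieces of $\phi$ as the line $s=0$, with lengths changed by factors $1+o(1)$. We transfer the $I_i$ to these pieces by affine maps. Those with $|I_i|\ge\Lambda^{-4}$ become new sites, and the rest is discarded.

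On a new site, $T$, $a$ and $\sin\theta$ have changed by factors $1+o(1)$. In the coordinates $(s,x)$, its block is therefore close to the parallelogram of height $|I_i|$ and slope $\phi_x$ over $I_i$. This lies well inside one piece, so the construction can be iterated. We start from a periodic row of sites of length $L=Q^{-1}\Lambda^{-3}$ and continue until all sites are terminal.

\step{Step 2: the line energy}
Consider an edge created on a site of size $e^T$. If the tangential component of $v$ has modulus $1-w$ there, we charge $\frac\pi{2T}w^2$ per length. Put $U_\alpha=c\,\ell\,T^{-3/2-\alpha}G(h)$. By (\ref{ode}), the edges of a block off the axis are charged
$$
(1+o(1))\,\frac\pi T\,a^4H\,\mathsf C=(\mathsf k\mathsf C+o(1))\,U_0/T .
$$
The new tangential component on the axis is $h+a\sin\theta\,(\phi_x+o(1))$. Its mean is exactly $h$, because the potential is unchanged at the ends of the site. Taylor's formula and (\ref{ode}) give
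$$
\sum_{\rm new\ sites}U_\alpha\le U_\alpha\Big(1-\frac{\mathsf k\mathsf V-(\frac32+\alpha)\mathsf D-o(1)}T\Big).
$$
Let $\bar U=(c+o(1))L\Lambda^{-3/2}G(h)$ be the initial value of $U_0$. Taking $\alpha=0$, we see that the charges of all blocks and the values $U_0$ of all terminal sites add up to at most $\bar U$. Taking $\alpha=\beta$, we see that the terminal values $U_\beta$ add up to $O(\Lambda^{-\beta}\bar U)$.

A terminal site is charged $O(\ell\sin^4\theta/T)$. This is $O(T^{-1/2}U_0)$ for the first kind of terminal site and $O(\Lambda^{\beta/2}U_\beta)$ for the second. The discarded length is $O(\Lambda^{-3}L)$. Thus the total charge per period is at most $(1+o(1))\bar U$.

\step{Step 3: smoothing}
Let $\ell_e$ be the size of the site that creates the edge $e$. Then $\ln\ell_e\ge\Lambda^{\beta'}\gg\ln\Lambda$. For some $C$, the construction has the following properties. The length of $e$ is within a factor $\Lambda^C$ of $\ell_e$, and so is $\ell_{e'}$ for an adjacent edge $e'$. All angles are at least $\Lambda^{-C}$. Disjoint edges have distance at least $\Lambda^{-C}\max\{\ell_e,\ell_{e'}\}$. The total length per period is at most $\Lambda^CL$.

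Choose $C\ll C_1\ll C_2$. We surround each vertex by a disc of radius about $\Lambda^{-C_1}\ell_e$, and each edge by a strip $|n|\le\rho_e=\Lambda^{-C_2}\ell_e$. The discs are disjoint, the strips are disjoint outside the halved discs, and the radii add up to at most $\Lambda^{-4}L$.

In a strip we insert the N\'eel profile of \cite{O}. The tangential component becomes $1-w+w\chi_e(n)$, where
$$
\chi_e(n)=1-\frac{\ln(1+n^2\Lambda^{-2C_1})}{\ln(1+\rho_e^2\Lambda^{-2C_1})},
$$
and the normal component keeps its sign. In each disc we turn $m$ up to the pole and down to a constant in-plane value, within an annulus of width one. We take $m$ independent of $x_3$. The exchange energy, the anisotropy energy and $\int m_3^2$ are then $O(\Lambda^{-2}L)$.

By Fourier transformation, the stray-field energy is at most $\frac12\|{\rm curl}\,v\|^2_{\dot H^{-1/2}}+\int m_3^2$. The change of the normal component in a strip is odd in $n$, so it is the gradient of a function supported in the strip. We cut off these functions, and also the tangential fields $w\chi_e$, inside the discs. This gives ${\rm curl}\,v={\rm curl}(f_1+f_2)$. Here $f_1$ is the sum of the tangential fields, while $f_2$ is bounded, is supported in the discs, and has total variation $O(\Lambda^{-4}L)$.

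The extensions $w\chi_e(\sqrt{n^2+z^2})$ of the terms of $f_1$ have disjoint supports. Their Dirichlet integrals give $\frac12\|f_1\|^2_{\dot H^{1/2}}\le(1+o(1))\bar U$. Now mollify on scale one. The mollified $f_2$ has squared $\dot H^{1/2}$-norm $O(\Lambda^{-3}L)$, and the mollification error of $v$ is controlled by $\int|\nabla v|^2$. Hence $E(m)\le(1+o(1))\bar U$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lred}}
Let $\bar m$ be the vertical average of $(m_1,m_2)$. Test functions that do not depend on $x_3$ in the film and are harmonic outside show that
$$
\int|\nabla u|^2\ge\int\frac{|k\cdot\widehat{\bar m}|^2}{2|k|+|k|^2}.
$$
Let $v$ be a mollification of $\bar m$ on a large fixed scale $R$. Let $W$ be the harmonic extension of the $L^2$ field that is divergence-free in the coordinates $p$ and has the same curl as $v$. Then $\frac12\int|\nabla W|^2\le(1+C/R)\int|\nabla u|^2$. Moreover
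$$
\int(1-|v|^2+|\nabla v|^2)\lesssim_R\int_\Omega(m_3^2+|\nabla m|^2)\lesssim E(m).
$$
The bound for $m_3$ is Lemma 3 of \cite{O}. Its proof, which tests with $\bar m_3$ times a function of $x_3$, applies unchanged when $m$ depends on $x_2$. We choose $R$ large and then $\eta_0$ small.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lflat}}
We formulate the steps so that they can be used again for Lemma \ref{lblock}.

\step{Step 1: removal of Bloch lines}
Let $Y$ be a rectangle and $\bar\rho\le1$. Assume that all balls with center in $Y_{\bar\rho}$ and radius in $[\bar\rho/M,\bar\rho]$ are flat, and that $\hat\mu(Y_{8\bar\rho})\le\mm$ with $\mm$ small. In the lemma we may suppose that $\mm$ is small. Then $B_1$ is tame, and we can take $Y=[-\frac14,\frac14]^2$ and $\bar\rho=1/M$.

For $j\ge1$ with $\rho_j=2^j/r\le\bar\rho$, let $W_j(p)$ be the mean of $W$ over $\{|p'-p|\le\rho_j\le z\le2\rho_j\}$. Let $\bar W$ be the mean over $Y_{8\bar\rho}$. Put
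$$
o_j(p)^2=\rho_j^{-1}\mu\{|p'-p|\le2\rho_j,\ \rho_j\le z\le4\rho_j\},\qquad o_0(p)^2=r\,\mu(B_{20/r}(p)),
$$
and $W^*=\sum_{j\ge0}o_j+C_Y\mu(Y_{8\bar\rho})^{1/2}$. By Poincar\'e's inequality, $|W_j-\bar W|\lesssim W^*$. Also $\int W^{*2}dp\lesssim_Y\mu(Y_{8\bar\rho})$.

Call a curve {\it regular} if its length in every disc is at most three times the radius. For a subset $\Gamma$ of such a curve, $\int_\Gamma o_j^2$ is bounded by the energy near $\Gamma$ at heights about $\rho_j$. There are $O(T)$ indices with $\rho_j\le\delta^3$, and $O(\ln T)$ others. The Cauchy--Schwarz inequality, applied to the two groups separately, gives
\begin{equation}\label{trace}
\int_\Gamma W^{*2}\lesssim\delta\,\hat\mu(\Gamma_{\delta^2})+\delta^{5/2}\mm .
\end{equation}

Let $U_1$ be the set of $p\in Y_{\bar\rho}$ with $\hat\mu(B_\rho(p))\ge\rho$ for some $\rho\le\bar\rho$. Let $U=U_1\cup\{W^*>\eps_0\}$. By Vitali's lemma, $|U|\lesssim_Y\mm^2+\mu(Y_{8\bar\rho})$. Define $\psi_0$ by $\nabla\psi_0=v-W(\cdot,0)+\bar W$. For $p\notin U$, tameness propagates flatness to all balls $B_\rho(p)$ with $2/r\le\rho\le\bar\rho$. By the trace inequality, $\nabla\psi_0$ is in the mean within $C\eps_0$ of a unit vector on each of them.

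Let $\psi$ be the mollification of $\psi_0$ with a smooth $1$-Lipschitz radius comparable to $1/r+{\rm dist}(p,U^c)$. For every constant vector $c$, $|\nabla\psi-c|$ is bounded by a multiple of the mean of $|\nabla\psi_0-c|$ over the mollification disc. Thus $\omega=|1-|\nabla\psi||$ satisfies
\begin{equation}\label{omega}
\omega\le\tfrac1{10}\ \mbox{ on }Y,\qquad\omega\le|W_1-\bar W|+Co_0\ \mbox{ off }U,
\end{equation}
and
\begin{equation}\label{close}
\int_Y|v-\nabla\psi|\lesssim_Y\mm^2+\delta^{5/4}\mm^{1/2}.
\end{equation}

We call $\int_\Gamma\omega$ the {\it error} of a curve $\Gamma$. Along a segment, $\psi$ increases by at most length plus error. Along a flow line of $\nabla\psi$, it increases by at least length minus error. In particular flow lines are regular. Since $\omega\lesssim1_{U_1}+W^*$, Vitali's lemma and (\ref{trace}) show that segments and flow arcs satisfy
\begin{equation}\label{H}
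\int_\Gamma\omega\le(\delta\,\nu(\Gamma_b))^{1/2}+\nu(\Gamma_b)\qquad\mbox{if $b\ge\delta$ and $\nu(\Gamma_{b'})<b'$ for all $b'\ge b$,}
\end{equation}
where $\nu=C\hat\mu+\delta^{1/4}\mm\,dp$ on $Y_{8\bar\rho}$.

\step{Step 2: flow lines are almost straight}
This step uses only that $\omega\le\frac1{10}$, that (\ref{H}) holds with a small total mass $|\nu|$, and that $\psi$ is uniformly close to an affine function whose unit gradient points upwards. After a fixed dilation the rectangle is as large as needed. Let $\varphi(b)=\min\{b,b^3/\delta\}$.

Let $p$ range over a bounded part of a line $y=y_0$. Let $q_i$, $i\ge0$, be the first point of its flow line at height $y_0+3-2^{-i}$. For a small constant $c$, let $a_i(p)$ be the least $a\ge\delta$ such that
\begin{equation}\label{tube}
\nu([p,q_i]_b)\le c\,b\,\varphi(b)\qquad\mbox{for all }b\ge a .
\end{equation}
By (\ref{H}), for $b\ge a_i$ all segments and flow arcs in $[p,q_i]_b$ have error at most $c'b^2$, with $c'$ small. A curve that departs by $b$ from its chord is longer than the chord by a multiple of $b^2$. We draw two conclusions.
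\begin{itemize}
\item The flow arc lies in $[p,q_i]_{a_i}$. Along the chord, $\psi$ increases at unit rate up to an error $a_i^2$.
\item Suppose that two consecutive segments of length $l$ are taken from two such chords with widths $a_i\le b$. Then they form an angle $\lesssim b/l$. Otherwise the segment joining their outer ends would be too short for the increase of $\psi$.
\end{itemize}
We claim that $\bar a(p)=\sup_{p'}(a_0(p')-|p-p'|)$ satisfies
\begin{equation}\label{abar}
\int\varphi(\bar a)\,dx\lesssim\delta^2+|\nu| .
\end{equation}
To each $p$ with $a_0(p)>\delta$ assign an index $i$ that maximizes $4^{-i}a_i(p)$. Then $a_{i+1}\le4a_i$ and $a_0\le4^{-i}a_i$. The tube $[p,q_i]_{a_i}$ has $\nu$-measure at least $c\,a_i\varphi(a_i)$.

Suppose that the tubes of two points $p,p'$ with index $i$ meet, and that $a_i(p')\le2a_i(p)=:2b$. We show $|p-p'|\lesssim2^ib$, and may assume $b\ll2^{-i}$. The two chords of index $i+1$ come within $Cb$ of each other at least $2^{-i-2}$ below their top. If they cross more than $2^{-i-3}$ below the top, we apply the angle bound at the crossing. If not, their horizontal distance is an affine function of $y$ that keeps its sign up to that height, and the bound follows as well.

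For each $i$, Vitali's procedure now selects disjoint tubes, of widths $b_{ij}$, with $\sum_jb_{ij}\varphi(b_{ij})\lesssim|\nu|$. We obtain
$$
\int\varphi(\bar a)\,dx\lesssim\delta^2+\sum_{i,j}2^ib_{ij}\,\varphi(4^{-i}b_{ij})\lesssim\delta^2+\sum_i2^{-i}|\nu|,
$$
which is (\ref{abar}).

\step{Step 3: a smooth approximation}
We apply Step 2 on every horizontal line of a small square, forwards and backwards. Let $a(p)$ be the sum of the two values of $a_0(p)$. Then
\begin{equation}\label{aint}
\int\varphi(a)\,dp\lesssim\delta^2+|\nu|,\qquad a\,\varphi(a)\lesssim\delta^3+|\nu| .
\end{equation}
The two chords at $p$ form an angle $\lesssim a(p)$. Let $L_p$ be the line through the forward chord, and $\ell_p$ the affine function with unit gradient along it and $\ell_p(p)=\psi(p)$. Joining an arbitrary point of the square to the far ends of the two chords gives
\begin{equation}\label{sand}
|\psi-\ell_p|\lesssim a(p)^2+{\rm dist}(\cdot,L_p)^2 .
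\end{equation}

Put $\tilde a(p)=\inf_{p'}(a(p')+{\rm dist}(p,L_{p'}))\le a(p)$. Attach to $p$ a nearly optimal $\ell_{p'}$, and a box centered at $p$, of length $c$ along $L_{p'}$ and width $c\,\tilde a(p)$. On this box $\tilde a\le3\tilde a(p)$. By (\ref{sand}), the directions attached to its points differ by $O(\tilde a(p))$. For small $c$ this implies $\tilde a\ge\tilde a(p)/3$ on the box. So the boxes define a slowly varying metric, and there is an adapted partition of unity with bounded overlap \cite[Section 1.4]{Ho}.

We use it to patch the attached affine functions. On overlapping boxes they differ by $O(\tilde a^2)$. The result $\tilde\psi$ therefore satisfies
\begin{equation}\label{tilde}
|\psi-\tilde\psi|+\big|1-|\nabla\tilde\psi|\big|\lesssim a^2,\qquad|\nabla\tilde\psi(p)-\nabla\ell_p|\lesssim a(p),\qquad|\nabla^2\tilde\psi|\lesssim1 .
\end{equation}

\step{Step 4: entropy production}
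Since $|v|\le1$,
$$
|v-\nabla\tilde\psi|^2\le1-|\nabla\tilde\psi|^2-2\nabla\tilde\psi\cdot(v-\nabla\tilde\psi).
$$
We replace $v$ by $\nabla\psi$ on the right and integrate by parts against a cut-off. This bounds the local integral of the left side by $\int(a^2+|v-\nabla\psi|)$. By (\ref{ext}),
$$
\Phi(v)-\Phi(\nabla\tilde\psi)=-i\lambda\,(v-\nabla\tilde\psi)+O(a^2+|v-\nabla\tilde\psi|^2),
$$
where $\lambda$ is evaluated at the argument of $\nabla\tilde\psi$. We treat the linear term in the same way. No second derivative of $\zeta$ appears, because ${\rm div}(i\nabla\zeta)=0$. Thus
\begin{equation}\label{prod}
\Pi(\zeta)=\int\zeta\,{\rm div}\,\Phi(\nabla\tilde\psi)+O\Big(\|\nabla\zeta\|_\infty\int(a^2+|v-\nabla\psi|)\Big),\qquad|{\rm div}\,\Phi(\nabla\tilde\psi)|\lesssim a^2 .
\end{equation}
Splitting at $a=\sqrt\delta$, we get from (\ref{aint}) that $\int a^2\lesssim(\delta^3+\delta\mm)^{2/3}+\mm^{3/2}$. Together with (\ref{close}) this proves the lemma.

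%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{llim}}
Fix a small disc in the domain, of radius $r_0$, and put $r_k=M^{-k}r_0$. Let $n_k$ be the number of $r_k$-discs needed to cover the centers of non-flat balls of radius $r_k$ in it. We cover the centers of level $k+1$ by discs of radius $r_k/2$, and distinguish whether the doubled balls are tame. This gives
$$
n_{k+1}\le CC_0^2\,n_k+C_M\,\hat\mu(B_{2r_0})/r_k .
$$
Since $M\gg C_0^2$, the products $r_kn_k$ are bounded.

We take a partition of unity on scale $c_0r_k$. On flat balls we use Lemma \ref{lflat} together with $\min\{1,\mm^{3/2}\}\le\mm$, and on the others we use the trivial bounds. It follows that $v$ is within $O(r_k^{1/2})+o(1)$ in $L^2$ of a compact set of unit fields. It also follows that $\limsup|\Pi(\zeta)|\le C(\|\zeta\|_\infty+r_k\|\nabla\zeta\|_\infty)$. Letting $k\to\infty$, we obtain (i), $|v|=1$, and that $\Pi$ is a measure. The limit is curl-free because $\mu\to0$.

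Suppose that $|\Pi|$ charges the complement of $J$. As the divergence of a bounded field, $\Pi$ vanishes on $\HH$-null sets. By (B) we find a point of vanishing mean oscillation at which $\hat\mu(B_r)/|\Pi|(B_r)$ stays bounded and the sign of $\Pi$ has a Lebesgue point. We may also require $|\Pi|(B_r)\le C|\Pi|(B_{c_0r/2})$ along a sequence $r\to0$. The limit of (\ref{key2}) then gives $|\Pi|(B_r)=o(\hat\mu(B_r))$ along this sequence, a contradiction.

By diagonal arguments, the class of limit pairs is closed under rigid motions, change of sign, blow-up and limits. Blowing up at points of $J$ completes (ii), and the first assertions of (iii) follow as well. The entropy with $\lambda=\sin2\xi$ produces a multiple of $\sin^3\theta$ on $v_h$. So (\ref{key}) gives $g\gtrsim\sin^2\theta$ when $\sin\theta$ is small. If $\hat\mu\to0$, the recursion gives $\limsup r_kn_k\lesssim2^{-k}$, hence $\Pi=0$. Thus $g>0$ everywhere, and (iii) follows by lower semicontinuity.

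For (iv), take almost minimizers, apply Lemma \ref{lred}, and put $r=(Q\Lambda)^{-1}$. Choose a strip $x_0<x<x_0+r$ in which $\mu+\eps Q(v_1-h)^2dp$ has at most its average mass. In this strip choose a square on which $v_2$ has mean zero. In the view of that square, $T/\Lambda\to1$ and $\int(v_1-h)^2\lesssim\Lambda^{-1/2}$. The limit has $v_1=h$ and is curl-free, so it depends only on $y$. It is not constant. Hence $J$ contains a segment across the strip, and (ii) applies.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lcal}}
The jump $v_h$, rotated by an angle $\beta$, produces
$$
P(h,\beta)=\int_{\beta-\theta}^{\beta+\theta}\lambda'(\xi)\,(\cos(\xi-\beta)-h)\,d\xi .
$$
Exchanging the two traces changes the sign. So it suffices to consider $|P|$ for $h\in[0,1)$ and all $\beta$.

We start from a family which for $b=0$ is the entropy of Jin and Kohn \cite{JK}. For $0\le b<1$ let
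$$
n(\xi)=\sqrt{1-b}\,\cos\tfrac\xi2+i\sqrt{1+b}\,\sin\tfrac\xi2,\qquad\lambda'=\tfrac32\,{\rm Re}\,n^{-4}.
$$
The function $\lambda'$ is even and has no Fourier modes $0,\pm1$, so it defines an entropy with odd $\lambda$. The substitution $\xi\mapsto\sin\frac\xi2/n(\xi)$ makes the integrand a quadratic polynomial and gives
$$
P=\sin^3\theta\ {\rm Re}\,Z^{-2},\qquad Z=\cos\beta-bh+i\sqrt{1-b^2}\,\sin\beta .
$$
Here $|Z|^2=(1-b^2)\sin^2\theta+(h-b\cos\beta)^2$.

By Lemma \ref{lG}, the even function
$$
S=(1-h^2)^{3/4}\GG^{-1/2}=(1-h^2)^{(1-2\eps_1)/4}\,(1/k)^{(1+\eps_1)/2}
$$
has $S''<0$. We choose $b$ so that its tangent at $h_0$ is $C(1-bh)$, and divide the entropy by $C^2$. For $h\ge b$ we get $|P|/\GG\le S^2/(C(1-bh))^2\le1$. For $h\le b$ we get $|P|/\GG\le\sin\theta/(C^2(1-b^2)\GG)$, which increases strictly in $h$ and agrees with the first bound at $h=b$.

So $|P|/\GG$ has a nondegenerate maximum $1$ at $(h_0,0)$. It is the only maximum if $h_0>0$. If $h_0=0$, then $P$ is a multiple of $\sin^3\theta\cos2\beta$, and $\beta=\pi$ describes the same jump as $\beta=0$. We remove the maxima of $|P|$ at $\beta=\pm\frac\pi2$ by adding a small multiple of $\cos4\xi$ to $\lambda'$ and normalizing again. By symmetry the remaining maximum does not move.

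It remains to adjust $\lambda'(\theta_0)$. Put $q=P(\cdot,0)$. For odd $\lambda$, the function $P$ is even in $\beta$, and
$$
q''\sin\theta=2\lambda'(\theta),\qquad\partial_\beta^2P(h,0)=\sin^2\theta\,q''+hq'-q .
$$
We want $q''(h_0)=-(1+2\eps_1)G^{\eps_1}|G''|(h_0)$. By (\ref{ode}) and $G\le1$, this implies (\ref{fbound}). This value is negative and less than $\GG''(h_0)$. So with this value the Hessian of $\GG-P$ at $(h_0,0)$ is positive definite too.

Add to $q$ the function $q_1=\frac\alpha2(h-h_0)^2\chi((h-h_0)/\rho)$, where $\alpha$ is the required correction and $\chi$ is a cut-off. This is achieved by adding $-\frac12\,{\rm sgn}(\sin\xi)\,q_1'(\cos\xi)$ to $\lambda$. Near $(h_0,0)$, the change of $P$ is
$$
\tfrac12\big(q_1(\cos(\theta+\beta))+q_1(\cos(\theta-\beta))\big)
$$
up to a cubic error which is uniform in $\rho$. Since $q_1\le\frac12\max\{\alpha,0\}(h-h_0)^2$, the strict maximum persists in a neighborhood independent of $\rho$. The change of $P$ is everywhere $O(\min\{\rho,\theta\}\,\theta^2)$, and this is $o(\GG)$ uniformly as $\rho\to0$. We take $\rho$ small.

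%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lrig}}
Let $\chi_\xi$ be the indicator function of $\{\xi<\arg v\le\xi+\pi\}$. The map $v\mapsto e^{i\xi}\chi_\xi$ is a bounded pointwise limit of entropies, namely of its smooth averages in $\xi$. Since $\HH\llcorner J$ is locally finite, Lemma \ref{llim} gives
$$
e^{i\xi}\cdot\nabla\chi_\xi=[\chi_\xi]\sin\xi\ \HH\llcorner J .
$$
The jump $[\chi_\xi]$ is the same at all points of $J$. In particular $\chi_0$ depends only on $y$, and it has different one-sided means at the heights of $J$. There are only countably many such heights. The closeness assumption forces entropy production in both the left and the right half of every large disc, away from the center. So $J$ is unbounded in both directions. After a translation, $J_0=J\cap\{y=0\}$ has positive length.

For $0<\xi<\pi$, the function $\chi_\xi$ is monotone on lines of direction $e^{i\xi}$ and takes only two values. So on almost every such half-line issuing upwards from $J_0$, it equals $1_{\{\xi<\theta_0\}}$. A typical point that is seen from two points of $J_0$ under angles $\xi_1<\theta_0<\xi_2$ therefore satisfies
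\begin{equation}\label{cone}
\xi_1\le\arg v\le\xi_2 .
\end{equation}
Such points exist at all heights $y>0$. Hence $\chi_0=1$ for $y>0$, and likewise $\chi_0=0$ for $y<0$. This shows $J=J_0$.

In the upper half-plane there is no vortex, since $v_2\ge0$. By (A), $v$ is locally Lipschitz there, and its flow lines are straight and do not cross. By (\ref{cone}), $v=e^{i\theta_0}$ on the half-line of that direction from each density point of $J_0$. Every other flow line is trapped between two of these half-lines, so $v=e^{i\theta_0}$ for $y>0$. The lower half-plane is treated in the same way.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Lemma \ref{lcell}}
Along a characteristic, $\int w\,ds$ and $\int\dot\Gamma^2ds$ are bounded in terms of $A$. We work in $|x|\le3$ and at times up to a small $s_1(A)\gg1/K$, where the lateral boundary plays no role.

Two characteristics have the same $w$ almost everywhere on their intersection. We choose countably many that carry the largest total mass $\int w^2ds$, and replace $\sigma$ by $w^2ds$ on their union. Then $w$ is a function of the point, and $\sigma\llcorner\Gamma=w^2ds$ for every characteristic.

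\step{Step 1: estimates along characteristics}
By (\ref{sub}), on every time interval $I$,
\begin{equation}\label{bend}
\int_I\Big|\dot\Gamma-\frac1{|I|}\int_I\dot\Gamma\Big|^2ds\le2\int_Iw\,ds .
\end{equation}
This also holds for two characteristics joined at a common point. We note a consequence. If $\phi$ is bounded and $\int_Iw\lesssim|I|^{1/2}$, then mean slopes over a time $\tau$ are $O(\tau^{-1/4})$. Following a characteristic for the time $\tau$ and applying (\ref{sub}) then shows that
\begin{equation}\label{holder}
\phi\mbox{ is locally bounded in }C^{1/2}.
\end{equation}

Choose measurably a characteristic through each point $(s,x)$. Let $a_\tau^2$ and $u_\tau$ be the means of $w$ and $\dot\Gamma$ along it over $[s,s+\tau]$. Suppose that two of these curves, both with $a_\tau\le\alpha$, meet at time $s'$. By (\ref{bend}), their starting points differ by $\lesssim\alpha\tau\,(\frac\tau{s+\tau-s'})^{1/2}$. Moreover
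$$
a_\tau^3\le\frac{2a_\tau}\tau\int_{\Gamma\cap\{a_\tau^2\le2w\}}\frac{d\sigma}w .
$$
Fubini's theorem gives
\begin{equation}\label{cubic}
\int a_\tau^3(s,x)\,dx\lesssim\int_{\{s<s'<s+\tau\}}\Big(\frac\tau{s+\tau-s'}\Big)^{1/2}d\sigma .
\end{equation}
If $x$ ranges over a subset, $\sigma$ may be restricted to any set containing the corresponding arcs.

We also have $a_\tau^4\le As^{-1/4}/\tau$. Multiplying (\ref{cubic}) by the square root of this bound and integrating in $s$ gives $\iint a_\tau^5\lesssim_A\tau^{1/8}$. Since $|u_\tau-u_{2\tau}|\lesssim a_{2\tau}$, the suprema of $a_\tau$ and $|u_\tau|$ over dyadic $\tau\le s_1$ are bounded in $L^5$ by $C(A)$. The same estimates hold for the backward means $a_\tau^-$, for $s\ge\max\{10\tau,\frac32s_0\}$.

\step{Step 2: a piecewise affine solution}
Let $\tau(s)=s_0/100$ for $s\le3s_0$, let $\tau(s)=\tau_1$ for $s\ge4s_0$, and interpolate linearly. The parameter $\tau_1$ will tend to zero. Put $\eta=\tau/s_0$, so that $\int\eta^{3/2}\tau^{-1}ds\lesssim1$. Write
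$$
S_\tau g(x)=\inf_{x'}\Big(g(x')+\frac{(x-x')^2}{2\tau}\Big),\qquad S^*_\tau g=-S_\tau(-g),
$$
and define for $s\ge\frac32s_0$
$$
\hat\phi(s)=S^*_\tau S_{2\tau}\,\phi(s-\tau)-\int_{s_0}^s\eta .
$$
By \cite{LL}, $|\hat\phi_{xx}|\le1/\tau$. The first term lies between $S_\tau^*\phi(s+\tau)$ and $S_\tau\phi(s-\tau)$. It is a subsolution, because $s\pm\tau(s)$ increase and $S^*_lS_l\le{\rm id}\le S_lS_l^*$.

Fix a small $\vartheta$ and cut time into slabs of length $l=\vartheta\tau$. In a slab, let $F$ and $B$ be the classical solutions of (\ref{hj}) that agree with $\hat\phi$ at its beginning and at its end. Then $B\le\hat\phi\le F$. Put
$$
\alpha=\big((F-B)/l\big)^{1/2},\qquad\bar a=a_{\tau'}+a^-_{\tau'}+\sqrt\eta,
$$
where $\tau'\in[2\tau,4\tau)$ is dyadic. Comparing with the ends of the chosen characteristic, and using the bound on second derivatives, we find
\begin{equation}\label{gap}
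\eta\lesssim\alpha^2\lesssim\bar a^2/\vartheta,\qquad|F_x-u_{\tau'}|\lesssim\bar a .
\end{equation}
Since $F-B\ge0$ has second derivative $O(1/\tau)$, we have $|\alpha_x|\lesssim\sqrt\vartheta/l$.

At the beginning of the slab choose points $x_{j+1}=x_j+\alpha_jl$, where $\alpha_j=\alpha(x_j)$. Near $x_j$, apply the Galilean transformation that removes the tangent plane of $F$. Measure $s$, $x-x_j$ and $\phi$ in units of $l$, $\alpha_jl$ and $\alpha_j^2l$. Then $F=0$ and $B=-1$, up to errors $O(\sqrt\vartheta)$ in $C^1$. In these units put $V_j=1+4|x|-8s$, which solves (\ref{hj}).

Let $Z=\min\{V_j,V_{j+1}\}$ between the axes of $V_j$ and $V_{j+1}$. Then $Z>F$ at the beginning of the slab and $Z<B$ at its end. So the functions
$$
\Psi=\max\{B,\min\{F,Z\}\}
$$
of the different slabs fit together. To make $\Psi$ piecewise affine, we replace the data $\hat\phi$ on the slab boundaries by their interpolants on a mesh of size $\vartheta^2\sqrt\eta\,\tau$, and extend each affine piece as a solution. The resulting edges do not meet within the slab. In the above units, $F$ and $B$ change by $O(\vartheta)$ in the Lipschitz norm.

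Besides these mesh edges, each $j$ contributes a bounded number of graphs with jumps $O(\alpha_j)$. Therefore, locally and with absolute constants,
\begin{equation}\label{out}
|\Psi-\hat\phi|\lesssim\alpha^2l,\qquad|\Psi_x-F_x|\lesssim\alpha,\qquad{\rm cost}(\Psi)\lesssim\iint\alpha^3/l .
\end{equation}
By Step 1 and (\ref{gap}), $\|\Psi_x\|_{L^5}\le C(A,\vartheta)$, and the cost in $\{s\le4s_0\}$ is at most $C(A,\vartheta)$. Applying (\ref{gap}) with a constant $\tau\to0$ gives the asserted bound on $\phi_x$.

We shall also use the coarea formula. If $\Psi$ and $R$ are piecewise affine solutions, then the cost of the interface $\{\Psi-R=\lambda\}$, integrated over $\lambda$, equals
\begin{equation}\label{coarea}
\frac1{64}\iint|\Psi_x-R_x|^5 .
\end{equation}

\step{Step 3: the sharp constant}
Almost every point for $\sigma$ lies on a characteristic $\Gamma$ such that $\Gamma$ and $\phi|_\Gamma$ are differentiable there, $w>0$, and $w^2$ has a Lebesgue point. We may also assume that $\sigma(B_r\setminus\Gamma)=o(r)$. We blow up at such a point, in the frame where $\dot\Gamma=0$. By (\ref{sub}) and (\ref{holder}) the blow-ups are compact.

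A limit $\phi_0$ is a subsolution with $\phi_0(s,0)=-ws$. Through each point off the axis passes a straight line, extending until it meets the axis, along which equality holds in (\ref{sub}). So $\phi_0$ is $C^1$ off the axis, and $\partial_x\phi_0$ is the slope of this line. Slope zero contradicts (\ref{sub}) for large $s$. For any other slope $u$, we vary in (\ref{sub}) the point where the line meets the axis, and find $u^2=2w$. With $c=\sqrt{2w}$, the limit $\phi_0$ is thus an affine solution or one of the walls $\pm c|x|-ws$.

By the theorems of Egorov and Lusin there is a compact set $\mathcal K\subset\Delta\cap\{s>4s_0\}$ with the following properties. It omits $\sigma$-mass at most $1$ of this region. It is a finite disjoint union of compact subsets of characteristics. On it, $w$ and $\dot\Gamma$ are continuous and the blow-ups approach the above list uniformly.

Fix a large $m$. On each piece of $\mathcal K$, take those intervals of a time grid of mesh $m\tau_1$ that meet the piece. Around each of them, on a box of size $\gg m\tau_1$, the function $\phi$ equals one of the models up to $o(\tau_1)$. Points whose arcs miss $\mathcal K$ contribute $C(A,\vartheta)$ to the cost on any fixed compact subset of $\Delta$, by (\ref{cubic}). All other points lie within $O(\tau_1)$ of $\mathcal K$. Near affine models $\alpha=o(1)$, so these contribute $o(1)$.

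Consider the model $\phi_0=-c|x|-ws$, and put $\varsigma=1-|x|/(c\tau_1)$. Up to an additive constant, and up to errors that vanish with $\tau_1$ after rescaling,
$$
\hat\phi=\phi_0-\tfrac12c^2\tau_1\,\varsigma_+^2,\qquad\alpha^2\le c^2(\varsigma+\vartheta)_+ .
$$
In the strip $\varsigma\ge0$ we replace $\Psi$ by $\max\{\Psi,R\}$, where $R=\phi_0-\lambda c^2\tau_1$ and $\vartheta\le\lambda\le2\vartheta$. By (\ref{out}), $R<\Psi$ on $\{\varsigma=0\}$ and $R>\Psi$ on $\{\varsigma\ge3\sqrt\vartheta\}$. In the zone $-\vartheta\le\varsigma\le3\sqrt\vartheta$ we have $\alpha+|\Psi_x-R_x|\lesssim c\,\vartheta^{1/4}$. By (\ref{out}) and (\ref{coarea}), for a suitable $\lambda$ this zone costs $O(w^2\vartheta^{1/4})$ per unit time. The edge of $R$ costs exactly $w^2$ per unit time.

To confine the modification to its time interval, we first replace $R$ by its minimum with two affine solutions, of slopes $0$ and $2c$. They are placed so as to cut $R$ at times $C\tau_1$ from the beginning and from the end. By (\ref{out}) and (\ref{coarea}), the two ends cost $O_\vartheta(w^2\tau_1)$. The other wall is treated by the symmetry $\phi(s,x)\to-\phi(-s,x)$.

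We choose $\vartheta$ small, then $m$ large, then $\tau_1$ small. The modified $\Psi$ keeps its $L^5$ bound. Its cost in $\{s\ge2s_0,\ 2Ks\le\min\{x,1-x\}\}$ is at most $(1+\eps)\sigma(\Delta)+C(A,\eps)$.

\step{Step 4: the pattern}
Let $A_1=C(A)$ bound $|\Psi|$. For $\lambda\in[A_1,A_1+1]$ put
$$
\Psi'=\big(\min\{\Psi+\lambda,\ 4K\min\{x,1-x\}-8K^2s\}\big)_+ .
$$
For $s\le3s_0$ and $\eps\le x\le1-\eps$ we have $\Psi'=\Psi+\lambda$. For almost every $s_b\in(2s_0,3s_0)$, the function $\Psi'(s_b+\cdot,\cdot)$ is a pattern. We average $\mathsf V\le\mathsf C+\gamma\mathsf D$ over $\lambda$, and over $s_b$ with the weight $\varrho$.

By (\ref{coarea}), the new edges cost $C(A,\eps,K)$ on average. Next, $\frac12\Psi_x^2=-\Psi_s$, and $|\Psi-\phi|\lesssim s_0\bar a^2$ for $s\le3s_0$. With (\ref{cubic}) it follows that the average of $\mathsf V$ is at least the left side of (\ref{cell}) minus $C(A,\eps)$.

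In a slab with $s\le3s_0$, the edges of $\Psi$ lie on $O_\vartheta(1/s_0)$ graphs that cross the slab. Their speeds are within $O(\alpha)$ of the nearby values of $\Psi_x$. So the points where $\Psi$ is not affine on the parallelogram of size $\rho s_0/(1+\alpha)$ form a fraction $O_\vartheta(\rho)$ of the slab. The new interface does not enter a parallelogram whose size is a small multiple of $(K+|\Psi_x|)^{-2}$ times the difference of the two functions in the minimum. The logarithm of this difference is integrable in $\lambda$. By the $L^5$ bound and $a_\tau^4\le As^{-1/4}/\tau$ the relevant slopes are at most a power of $1/s_0$ below one half, so this second restriction matters only for a set of $\lambda$ whose measure is a positive power of $s_0$. Altogether the average of $\mathsf D$ is at most $\ln\frac1{s_0}+C(A,\eps,K)$. This proves (\ref{cell}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
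\pf{Lemma \ref{lblock}}
Fix $N$, and suppose that (\ref{block}) fails along a sequence with $T\to\infty$ and $v\to e^{i\theta_0}$. Constants may depend on $b$ and $\eps$. They do not depend on $N$ unless this is indicated. Applying (\ref{key2}) on Whitney squares, of size a small multiple of $y$, gives $\Pi(\xi)\le\frac\eps2\hat\mu(Y^*)+CN\delta^2$. Hence
\begin{equation}\label{weights}
\int_{Y^*}\varpi\,d\hat\mu\lesssim N\delta^2 .
\end{equation}

\step{Step 1: reduction to a density}
We apply Step 1 of the proof of Lemma \ref{lflat} once, on a large rectangle above the height $\frac14e^{-N}$. We then apply its Step 3 to the resulting $\psi$ on each Whitney square, and patch the results by a partition of unity. This gives $\tilde\psi$ and $a\ge\delta$ with
$$
\frac{|\psi-\tilde\psi|}y+\big|1-|\nabla\tilde\psi|\big|\lesssim a^2,\qquad|\nabla^2\tilde\psi|\lesssim\frac1y .
$$
By (\ref{aint}) and (\ref{weights}), $a\le\sqrt\delta$ and
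\begin{equation}\label{a3}
\int\frac{a^3}y\,dp\lesssim N\delta^3,\qquad\int\big(y^{1/4}+1_{\{y\le50e^{-N}\}}\big)\frac{a^3}y\,dp\lesssim\delta^3 .
\end{equation}
The right side of (\ref{close}) is $o(\delta^2)$, and $|\nabla\xi|\lesssim1$ for $y\ge3e^{-N}$. So the argument for (\ref{prod}) gives
\begin{equation}\label{density}
\Pi(\xi)=\int\xi\,{\rm div}\,\Phi(\nabla\tilde\psi)+O(\delta^2),\qquad|{\rm div}\,\Phi(\nabla\tilde\psi)|\lesssim\frac{a^2}y .
\end{equation}

\step{Step 2: good triangles}
On flow arcs, and on segments uniformly transversal to the horizontal, $y^{-1/4}$ has a bounded integral. Also $\hat\mu(Y^*)=o(\delta)$. By (\ref{trace}), these curves therefore satisfy (\ref{H}) with $\nu=Cy^{1/4}\hat\mu+\delta^{1/4}\mm\,dp$, and now $|\nu|\lesssim\delta^2$. We apply Step 2 of the proof of Lemma \ref{lflat} with this $\nu$ on the line $y_0=4e^{-N}$. It gives $\int\bar a^3dx\lesssim\delta^3$. For each $p$ on this line it also gives
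\begin{equation}\label{lower}
\psi\ge\ell_p-C\big(a_0(p)^2+{\rm dist}(\cdot,L_p)^2\big)\qquad\mbox{for }y_0\le y\le\tfrac32 .
\end{equation}
On the line, the supremum $\psi_*$ of the right sides is semiconvex, and $\psi-Ca_0^2\le\psi_*\le\psi$. The measure $\psi_*''$ has bounded mass.

Put $a_*=2bf\delta/\pi$, and divide the line into intervals of length $a_*/\sin\theta_0$. Call an interval good if it contains a point $p$ at which $\bar a\le A\delta$ and the maximal function of $|\psi_*''|$ is at most $A$. The other intervals have total length $O(1/A)$. For such a point,
\begin{equation}\label{twosided}
|\psi-\ell_p|\le C(A)\big(\delta^2+{\rm dist}(\cdot,L_p)^2\big).
\end{equation}
The upper bound holds on the line by the bound on $\psi_*''$. It extends upwards along segments parallel to $L_p$, by (\ref{tube}).

Let $p_0$ be the left end of a good interval, $e=\nabla\ell_p$ and $s_0=y_0/\sin\theta_0$. We introduce coordinates $(s,x)$ by
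$$
p_0+(s-s_0)\,e+x\,a_*/\sin\theta_0,
$$
and rescale by
$$
\phi=\frac{\psi-\ell_p}{a_*^2},\qquad\tilde\phi=\frac{\tilde\psi-\ell_p}{a_*^2},\qquad\hat a=\frac a{a_*},\qquad\sigma=\frac{2T}{\pi a_*^4}\,\mu\llcorner\{z\le\delta^2\},
$$
with $\sigma$ projected to the plane. By (\ref{twosided}) and (\ref{tube}), $|\phi|$ and $\int s^{1/4}d\sigma$ are bounded by $C(A)$ on the box of Lemma \ref{lcell}.

By (\ref{twosided}), the directions of two good intervals differ by at most $C(A)(\delta+|p-p'|)$. So their triangles $\Delta$ are disjoint if $K\ge K(A)$. For large $N$, the parts $\{s\le6s_0\}$ of their boxes have bounded overlap. By (\ref{weights}) and (\ref{a3}), after dropping further intervals of total length $O(1/A)$ we have
\begin{equation}\label{goodA}
\sigma\{s\le6s_0\}+\iint_\Delta\big(1+s_0^{-1}1_{\{s\le5s_0\}}\big)\hat a^3\le A .
\end{equation}

\step{Step 3: the Burgers limit}
Take any sequence of good intervals. We claim that a flow arc or a segment $\Gamma$ in the box, of fixed duration $\tau>0$, satisfies
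\begin{equation}\label{capacity}
a_*^{-2}\int_\Gamma\omega\le\big(\tau\,\sigma(\Gamma_{\delta^2})\big)^{1/2}+o(1).
\end{equation}
The neighborhood refers to the unscaled variables. We use (\ref{omega}). The box has $\hat\mu$-mass $O_N(\delta^3)$, so $\Gamma\cap U$ has length $O_N(\delta^3)$. The contributions of $o_0$, and of $W_j-\bar W$ for $\rho_j\approx\delta^3$, are $o(\delta^2)$ by the proof of (\ref{trace}). It remains to integrate $|W_1-W_j|$.

The length of $\Gamma$ exceeds that of its projection onto $e$ by $O_N(\delta^2)$. By (\ref{trace}), this excess contributes $O_N(\delta^3)$. So we may keep one point of $\Gamma$ in each vertical half-plane orthogonal to $e$, and integrate over these half-planes. In each of them, consider the means of $W$ over the half-circles of radii $\rho_1$ and $\rho_j$ about that point. Their squared difference is at most $\frac1\pi\ln\frac{\rho_j}{\rho_1}\le\frac T\pi$ times the Dirichlet integral over the half-disc. By Poincar\'e's inequality, they differ from $W_1$ and $W_j$ by terms with squared $L^2$-norm $\lesssim\mu(\Gamma_{\delta^2})$. This proves (\ref{capacity}).

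We now expand lengths to second order in $a_*$. The rescaled $\phi$ satisfies (\ref{sub}) up to the error (\ref{capacity}). Along polygons inscribed in a flow line, the reverse inequality holds up to the same error. The argument for (\ref{holder}) gives locally uniform convergence of a subsequence, and we may assume that $\sigma$ converges weakly. The limit satisfies (\ref{sub}) on the segments not charged by $\sigma$, and these are dense. Flow lines converge to $H^1$ graphs with $\int_Iw\le(|I|\,\sigma(\Gamma|_I))^{1/2}$ for all closed intervals $I$. These are characteristics. So Lemma \ref{lcell} applies to the limit, with a small $\eps'$ in place of $\eps$.

\step{Step 4: the production in a triangle}
Let $\chi=\chi_1(x)\chi_2(s)$. Here $\chi_1$ is supported in $[\eps',1-\eps']$ and equals $1$ on $[2\eps',1-2\eps']$. The function $\chi_2$ rises from $0$ to $1$ with derivative $\varrho$, and falls back to $0$ at times just below $\eps'/K$.

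We may subtract from $\Phi$ its affine approximation at $e$, because that part is divergence-free on gradients. Let $u$ be the component of $\nabla\tilde\psi$ orthogonal to $e$. By (\ref{ext}), the remainder has the component $-\frac f2u^2+o(u^2+a^2)$ along $e$, and a component $O(|u|^3+|u|a^2)$ across $e$. Moreover $\frac12u^2(1+o(1))=-a_*^2\tilde\phi_s+O(a^2)$.

Comparing $\tilde\phi$ and $\phi$ on $x$-intervals of length $\hat as$ shows that $|u|/a_*$ is bounded by $C(A)\hat a$ plus a multiple of the maximal function of the limit $\phi_x$. By (\ref{goodA}) and the $L^5$ bound, $u/a_*$ is therefore bounded in $L^3({\rm supp}\,\chi)$, independently of $N$. Integrating by parts, we obtain
$$
\limsup\,a_*^{-3}\int\chi\,{\rm div}\,\Phi(\nabla\tilde\psi)\,dp\le f\iint\chi_1\varrho'\phi+C(A,\eps',K).
$$
Since $\phi$ decreases in $s$, we have $\int\varrho'\phi\,ds\ge0$, and we can insert (\ref{cell}). The sequence of good intervals was arbitrary. So for large $T$ all good triangles satisfy
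$$
\int\chi\,{\rm div}\,\Phi(\nabla\tilde\psi)\,dp\le fa_*^3\big((1+\eps')\,\sigma(\Delta)+\gamma N+C(A,\eps',K)\big).
$$

\step{Step 5: summation}
We multiply by $\beta(p_0)$ and sum. By the choice of $a_*$, the measure $fa_*^3\sigma$ is a restriction of $T^{3/2}\mu/b$. There are $\sin\theta_0/a_*$ intervals per unit length, and
$$
fa_*^2\sin\theta_0=\frac{4b^2}{\pi^2}\,f^3\sin\theta_0\,\frac1T .
$$
On a triangle, $\beta-\beta(p_0)=O(y)$. By (\ref{weights}) and (\ref{a3}), this causes an error $O(\delta^2)$.

The part of ${\rm supp}\,\xi$ on which none of the functions $\chi$ equals $1$ has $dp/y$-measure at most $C(\eps'+1/A)N+C(\eps',K)$. By H\"older's inequality and (\ref{a3}), it contributes $O((\eps'+1/A)^{1/3}N\delta^2)$ to (\ref{density}) when $N$ is large. We choose $\eps'$ and $A$, then $K$, then $N$. Then (\ref{block}) holds along the sequence, a contradiction.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
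\pf{Lemma \ref{lsharp}}
If $\kappa=0$, take views of balls that nearly attain $\kappa(n)$. Their radii tend to infinity, and they are not tame. So their limit produces entropy, and $g\not\equiv\infty$. If $\kappa>0$, then Lemma \ref{lup} and Lemma \ref{llim}(iii),(iv) show that $g<\infty$ and $\gamma<\infty$.

In both cases $c=\min g/\GG$ is positive and attained at some $h_0\in[0,1)$, by Lemma \ref{llim}(iii). We derive a contradiction from each of the assumptions
$$
\kappa=0,\qquad\mbox{or}\qquad0<c\,\kappa<b<c_*(1+2\eps_1)^{-3/2}\quad\mbox{for some }b .
$$
The lemma then follows by letting $\eps_1\to0$. In the first case put $b=1$. Fix
$$
0<\gamma_1<\gamma_2<\tfrac32\GG(h_0).
$$
In the second case we also require $\gamma_1>\frac{8b^2}{\pi^2}\gamma f^3\sin\theta_0$, which is possible by (\ref{gamma}) and (\ref{fbound}). The remaining parameters are chosen in the order $\tau_0$, $\eps$, $N$, $\eta$, $j_*$.

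Let $\Phi$ be the entropy of Lemma \ref{lcal}. Put $\tilde\mu=\hat\mu/c$, and define the deficit $\DD(\zeta)=\int\zeta\,d\tilde\mu-\Pi(\zeta)$. For a limit pair, $\DD$ is a nonnegative measure. If it vanishes, almost every jump is $v_{h_0}$. We take a sequence of views that converges to $(v_{h_0},g(h_0)\HH)$. Along it, $\DD(\zeta)\to0$ for each fixed $\zeta$.

\step{Step 1: stopping}
Call $B_r(p)$ {\it straight} if the mean of $|v-v_{h_0}(\cdot-p)|$ over it is at most $\eta$. Put $r_k=e^{-k}$ and $k_*=\lfloor\tau_0T\rfloor$. For $|x|\le3$, let $k(x)$ be the largest $k\le k_*$ for which there are heights $0=y_0,\dots,y_k$, with $|y_{i+1}-y_i|\le r_i/10$, such that all balls $B_{r_i}(x,y_i)$ are straight. Put $r(x)=r_{k(x)}$. This tends to zero uniformly along the sequence.

If two straight balls of comparable size overlap substantially, the heights of their centers differ by $O(\eta)$ times the radius. By induction on the level, the final heights above $x$ and $x'$ differ by $\lesssim\eta\,(r(x)+r(x')+|x-x'|)$. Hence there is an $O(\eta)$-Lipschitz function $\mathsf y$ such that $B_r(x,\mathsf y(x))$ is straight, with $C\eta$ in place of $\eta$, for all $r\in[r(x),1]$.

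Put $\eps_2=100^{-j_*-1}e^{-N}/L_0$ and
$$
\rho(x)=\sup_{x'}\big(r(x')-\eps_2|x-x'|\big),\qquad\rho_j=100^j\rho\quad(0\le j\le j_*).
$$
Let $\mathsf d=\max\{|y-\mathsf y(x)|,z\}$, $\zeta(x)=(1-|x|)_+$ and $\chi(s)=\min\{1,(2-s)_+\}$. Define
$$
\xi=\zeta\,\chi(\mathsf d),\qquad\xi_j=\zeta\,\chi(\mathsf d/\rho_j),\qquad\mm_j=\int(\xi-\xi_j)\,d\tilde\mu,\qquad\mathsf s=\frac1T\int\zeta\ln\frac1\rho\,dx .
$$
The number $\mathsf s$ measures the fraction of scales over which the wall stays straight. We have $\DD(\xi)\to0$ and $\mm_0\lesssim1$.

\step{Step 2: below the stopping scale}
Split $\xi_j$ by a partition of unity $\beta_I(x)$ into pieces $\xi_I$ of width $|I|\approx\rho_j$. A view of such a piece has the logarithm $T_I=T-\ln\frac1{|I|}$. Apart from pieces of arbitrarily small total length, these views have bounded energy. Since limit pairs have nonnegative deficit, compactness gives
$$
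\int\xi_I\,d\tilde\mu\ge(T/T_I)^{3/2}\,\Pi(\xi_I),
$$
up to errors whose sum is $o(1)$. By straightness, $\Pi(\xi_I)=(\GG(h_0)+O(\eta))\int\beta_I\zeta\,dx+o(|I|)$. For small $\eta$ we conclude that
\begin{equation}\label{leaves}
\DD(\xi_j)\ge\gamma_2\,\mathsf s-o(1).
\end{equation}
The same argument gives $\DD(\xi')\ge-o(1)$ for every bounded $\xi'\ge0$ that is supported in $\{\mathsf d\lesssim\rho\}$ and satisfies $|\nabla\xi'|\lesssim1/\rho$.

\step{Step 3: above the stopping scale}
We claim that for $1\le j\le j_*$
\begin{equation}\label{whitney}
\Pi(\xi-\xi_j)\le\frac{c\kappa}b\,\mm_j+\gamma_1\mathsf s+C\eps\,\mm_{j-1}+o(1),
\end{equation}
with $C$ independent of $\eps$, $N$, $\eta$ and $j_*$. If $\kappa=0$, we sum (\ref{key2}) over Whitney balls of size a small multiple of $\mathsf d$. This gives $C\eps\,\mm_{j-1}+C_\eps\kappa_0^2\,\mathsf s+o(1)$, and we take $\kappa_0$ small.

Let $\kappa>0$. For $k\ge0$ and $x'\in r_k\mathbb Z$ with $r_{k+N}\ge4\rho_j(x')$, consider
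$$
\frac{\zeta(x')}N\,\Big(1-\frac{|x-x'|}{r_k}\Big)_+\big(\chi(\mathsf d/r_k)-\chi(\mathsf d/r_{k+N})\big).
$$
If $\eta$ is small, Lemma \ref{lblock} applies at scale $r_k$ to the upper half of this function. By reflection it applies to the lower half. We sum over $k$ and $x'$.
\begin{itemize}
\item The first terms of (\ref{block}) give at most $\frac{c\kappa}b\mm_j+o(1)$.
\item The second terms give at most $\gamma_1\mathsf s+o(1)$, if $\tau_0$ and $\eps$ are small.
\item The weights $\varpi/N$ have a bounded sum, and they live in $\{\mathsf d\ge2\rho_{j-1}\}$. So the third terms give $C\eps\,\mm_{j-1}+o(1)$.
\end{itemize}
The sum of these functions differs from $\xi-\xi_j$ by three terms. The first comes from freezing $\zeta$ and is $O_N(\mathsf d)$. The second lives in $\{\mathsf d\ge e^{-N}\}$. Both contribute $o(1)$ by (\ref{key2}), since $\tilde\mu\to0$ away from the axis. The third lives in $\{\rho_j\le\mathsf d\le Ce^N\rho_j\}$ and has gradient at most $C\zeta/\mathsf d+O_N(1)$. By (\ref{key2}) it contributes $C\eps\,\mm_{j-1}+o(1)$. This proves (\ref{whitney}).

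Now $\DD(\xi)=\DD(\xi_j)+\mm_j-\Pi(\xi-\xi_j)$, with $\gamma_1<\gamma_2$ and $c\kappa<b$. So (\ref{leaves}) and (\ref{whitney}) imply
$$
\mm_j+\DD(\xi_j)+\mathsf s\le C\eps\,\mm_{j-1}+o(1).
$$
We choose $\eps$ with $C\eps\le10^{-3}$ and iterate:
\begin{equation}\label{small}
\DD(\xi_{j_*})+\mathsf s\lesssim1000^{-j_*}+o(1).
\end{equation}

\step{Step 4: early stopping creates deficit}
There is $R=R(\eta)$ with the following property. Far enough along the sequence, every $x$ with $|x|\le\frac12$ and $k(x)<k_*$ satisfies
\begin{equation}\label{early}
\DD(\chi_x)\ge\frac{r(x)}R,\qquad\chi_x=\chi\Big(\frac{|\cdot-(x,\mathsf y(x),0)|}{R\,r(x)}\Big).
\end{equation}
Otherwise we rescale by $r(x)$, pass to the limit along the sequence, and then let $R\to\infty$. This gives a limit pair on the half-space with zero deficit, which is $C\eta$-close to $v_{h_0}$ on all balls $B_{R'}(0)$ with $R'\ge1$. By Lemma \ref{lrig} it is a translate of $v_{h_0}$, by $O(\eta)$. But then the chain of straight balls above $x$ could be prolonged.

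If $|x|\le\frac14$ and $\rho(x)>r_{k_*}$, a near-maximizer $x'$ in the definition of $\rho(x)$ satisfies
$$
k(x')<k_*,\qquad\rho(x')\le2r(x'),\qquad|x-x'|\le r(x')/\eps_2 .
$$
Among these points, Vitali's lemma selects $x_i$ for which the $\chi_{x_i}$ have disjoint supports. For large $j_*$ we have $\xi_{j_*}\ge\frac14\sum\chi_{x_i}$. The last remark of Step 2, (\ref{early}) and (\ref{small}) then give $\sum r(x_i)\lesssim R\,1000^{-j_*}+o(1)$. Hence
$$
\big|\{|x|\le\tfrac14:\ \rho(x)>r_{k_*}\}\big|\le C(N,\eta)\,10^{-j_*}+o(1).
$$
For large $j_*$ this forces $\mathsf s\ge\tau_0/4$, which contradicts (\ref{small}).

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\pf{Proposition \ref{main}}
By Lemma \ref{lsharp}, $\gamma$ is finite. By (\ref{gamma}), Lemma \ref{lup} applies to every $c>c_*$. Hence $\limsup\Lambda^{3/2}e(h)\le c_*G(h)$. Lemma \ref{llim}(iv) and Lemma \ref{lsharp} give $(1+2\eps)\liminf\Lambda^{3/2}e(h)\ge c_*G(h)$, and $\eps>0$ is arbitrary. Restoring the unit of length produces the factor $t^2$.

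\end{document}
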